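\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defin}[theorem]{Definition}
\def\e{\varepsilon}

\begin{document}
\title{Embedding spanning trees under doubly logarithmic expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a graph on $n$ vertices contains every spanning tree of maximum degree at most $\Delta$ as soon as it is an $(n,d)$-expander with $d\ge(\Delta\log\log n)^C$, where $C$ is an absolute constant. Only vertex expansion is assumed, and the graph may be far from regular. For bounded $\Delta$ the best previous bound was $d\ge\Delta^{5\sqrt{\log n}}$. As one application, the threshold bias of the Maker--Breaker game in which Maker must build all bounded degree spanning trees is $(1+o(1))n/\log n$.
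\end{abstract}

\section{Introduction}

This paper shows that a very small amount of vertex expansion forces a graph to contain all spanning trees of bounded degree. Call a graph on $n$ vertices \emph{$\Delta$-universal} if it contains every tree on $n$ vertices with maximum degree at most $\Delta$.

Friedman and Pippenger \cite{FP} proved that expanding graphs contain all small trees of bounded degree. Haxell \cite{Hax} and Alon, Krivelevich and Sudakov \cite{AKS} extended this to nearly-spanning trees, and the latter authors asked what happens for spanning trees. For the path, constant expansion suffices, by a theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}. For general trees the known criteria demand much more. They do not apply to any graph of polylogarithmic degree unless one also assumes randomness or a bound on the eigenvalues.

Positional games are one setting in which neither is available. In the $(1:b)$ Maker--Breaker game on $K_n$, the players alternately claim one and $b$ free edges, respectively. Chv\'atal and Erd\H os \cite{CE} showed that Breaker can isolate a vertex if $b\ge(1+\e)n/\log n$. If $b\le(1-\e)n/\log n$, then Maker can build some spanning tree (Gebauer and Szab\'o \cite{GS}), and even a Hamilton cycle (Krivelevich \cite{Kr}). Prescribed spanning trees were studied, for much smaller biases, in \cite{FHK,JKS}. Our first theorem shows that they have the same threshold.

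\begin{theorem}\label{game}
There is $c>0$ such that the following holds for every $\e>0$ and all large $n$. If $b\le(1-\e)n/\log n$, then Maker can build a $(\log n)^c$-universal graph in the $(1:b)$ game on $K_n$.
\end{theorem}

Montgomery \cite{Mon} proved that the random graph $G(n,C\log n/n)$ is almost surely $\Delta$-universal for some $C=C(\Delta)$. Cohen Antonir, Lichev and Zhukovskii \cite{CLZ} recently made $C$ independent of $\Delta$. An \emph{$(n,r,\lambda)$-graph} is an $r$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} showed that such a graph is $\Delta$-universal if $r/\lambda\ge C(\Delta)\log^3n$. Our criterion gives all these results in a stronger form.

\begin{theorem}\label{random}
There are absolute constants $c,C>0$ with the following properties.
\begin{enumerate}
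\item For fixed $\e>0$, the random graph $G(n,(1+\e)\log n/n)$ is almost surely $(\log n)^c$-universal.
\item For $n\ge16$ and $\Delta\ge2$, every $(n,r,\lambda)$-graph with $r/\lambda\ge(\Delta\log\log n)^C$ is $\Delta$-universal.
\end{enumerate}
\end{theorem}

Both theorems are short consequences of our main result. It is stated in terms of the following notion, due to Johannsen, Krivelevich and Samotij \cite{JKS}.

\begin{defin}
A graph on $n$ vertices is an \emph{$(n,d)$-expander} if
\begin{enumerate}
\item every set $X$ of fewer than $n/(2d)$ vertices has at least $d|X|$ neighbors outside $X$, and
\item there is an edge between any two disjoint sets of at least $n/(2d)$ vertices.
\end{enumerate}
\end{defin}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n\ge16$, $\Delta\ge2$ and
$$d\ge(\Delta\log\log n)^C,$$
every $(n,d)$-expander contains every tree on $n$ vertices of maximum degree at most $\Delta$.
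\end{theorem}

For bounded $\Delta$, it was shown in \cite{JKS} that $d=n^{2/3+o(1)}$ suffices. Han and Yang \cite{HY} reduced this to $\Delta^{5\sqrt{\log n}}$. We do not know whether the factor $\log\log n$ in Theorem \ref{main} can be removed.

Sections 2 and 3 derive the applications. Section 4 explains the embedding and develops its tools, and Section 5 proves Theorem \ref{main}. Section 6 contains some remarks. Logarithms are natural unless a base is shown. Constants are not optimized, and inessential rounding is omitted.

\section{Embedding in random and pseudo-random graphs}

We use the following simple criterion.

\begin{lemma}\label{crit}
Let $d\ge3$. Suppose that every set $X$ of at most $n/d^2$ vertices has at least $d|X|$ neighbors outside $X$, and that there is an edge between any two disjoint sets of at least $n/d^2$ vertices. Then the graph is an $(n,d)$-expander.
\end{lemma}

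\begin{proof}
If $n/d^2<|X|<n/(2d)$, then $X$ has at least $n-|X|-n/d^2\ge n/2$ neighbors outside $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Let $p=(1+\e)\log n/n$ and $d=(\log n)^{1/10}$. The second condition of Lemma \ref{crit} fails with probability at most $4^ne^{-pn^2/d^4}=o(1)$. The first fails with probability at most
$$\sum_{1\le x\le n/d^2}\ \sum_{y<dx}\binom nx\binom ny(xp)^y(1-p)^{x(n-x-y)}\le\sum_{x\ge1}n^{-(\e-o(1))x}=o(1).$$
Theorem \ref{main} now gives the first part.

For the second part put $d=r/(4\lambda)$. The expander mixing lemma gives an edge between any two sets of more than $\lambda n/r$ vertices. Suppose that $|X|<n/(2d)$ and that $Y=X\cup N(X)$ has fewer than $(d+1)|X|\le3n/4$ vertices. The same lemma then gives $r\le3r/4+\lambda\sqrt{d+1}$, which is false. So the graph is an $(n,d)$-expander.
\end{proof}

\section{Embedding in the Maker--Breaker game}

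\begin{proof}[Proof of Theorem \ref{game}]
Put $d=(\log n)^{1/10}$ and $r=d^5$. By Theorem \ref{main} it suffices to build an $(n,d)$-expander. Maker uses the strategy of \cite{GS}, randomized as in \cite{Kr}. The game is finite and has perfect information, so it is enough that she succeeds with positive probability against every strategy of Breaker.

A vertex is \emph{active} until it has been served $r$ times. Its \emph{danger} is its degree in Breaker's graph, minus $2b$ times the number of times it has been served. In each move Maker serves an active vertex $v$ of largest danger. She picks a uniformly random edge at $v$ not owned by Breaker and claims it. If she owns it already, she claims any free edge.

Suppose $v_g$ is active before her move number $g$, and let $v_1,\dots,v_{g-1}$ be the vertices served so far. Let $\mu_i$ be the average danger of $J_i=\{v_i,\dots,v_g\}$ before move $i$. Then $\mu_1\le b$. If $J_{i+1}=J_i$, then $\mu_{i+1}\le\mu_i$. Otherwise $\mu_{i+1}\le\mu_i+(b+e_i)/|J_{i+1}|$, where $e_i\le b$ counts the edges just claimed by Breaker inside $J_{i+1}$.

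The terms $b/|J_{i+1}|$ add up to at most $b(1+\log n)$. The terms $e_i/|J_{i+1}|$ with $|J_{i+1}|\ge n/\log n$ add up to $O(b\log\log n)$. For the other terms, order the vertices so that the sets $J_i$ are initial segments. An edge whose later end is the $j$-th vertex contributes at most $1/j$, so these terms add up to at most $n/\log n$. Hence Breaker's degree at an active vertex is at most $b\log n+2br+o(n)$, and Maker always chooses among at least $\e n/2$ edges.

The first condition of Lemma \ref{crit} therefore fails with probability at most
$$\sum_{1\le x\le n/d^2}\binom nx\binom n{dx}\Big(\frac{4dx}{\e n}\Big)^{rx}=o(1).$$
Now let $X,Y$ be disjoint sets of size $n/d^2$. During these $rn$ rounds Breaker claims $O(n^2/d^5)=o(|X||Y|)$ edges. So in at least $r|X|/2$ moves Maker has conditional probability at least $|Y|/(2n)$ of picking an edge between $X$ and $Y$. She misses every time with probability at most $e^{-dn/4}=o(4^{-n})$.
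\end{proof}

\section{Embedding plan and main tools}

The method of Friedman and Pippenger needs a reservoir $A_0$ of spare vertices, and the problem is to cover the part of $A_0$ that remains unused. If the tree has many leaves, they can do this. Otherwise most of the tree consists of \emph{bare} paths, whose inner vertices have degree two, and we use a form of iterative absorption (see \cite{KKO}).

First we arrange that any leftover in $A_0$ can be covered by a few paths, called \emph{threads}. Then we place the threads in bare paths of the tree, using a set $A_1$ which is smaller than $A_0$. The leftover in $A_1$ is treated in the same way, and so on, until it is small enough to be absorbed directly.

There are two obstacles. First, $A_1$ must contain a good routing network, although it may be much smaller than $n/d$. This is dealt with in Section 4.2. Second, the bare paths can be much shorter than the girth, so two given vertices may be joined by only one path of the required length. We must therefore rearrange long stretches of the tree, together with their densely branching parts. We keep copies of these parts in stock, and have to route through copies of the correct shapes in the correct order. Lemma \ref{word}, which is the heart of the proof, shows that this is almost always possible. The rare failures are repaired in a small universal structure.

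From now on $G=(V,E)$ is an $(n,d)$-expander as in Theorem \ref{main}, and $C$ is sufficiently large. We may assume that $\Delta\ge3$. We may also assume that $d<n/2$, as otherwise $G$ is complete. In particular $n$ is large. Put
$$h=6\lceil(\log\log n)^3\rceil,\quad f=\lceil n2^{-h/3}\rceil,\quad L=\lceil\log^{10}n\rceil,\quad y_0=\lceil\log^3n\rceil,\quad\delta=10^{-3}.$$
We write $x\lesssim y$ if $x\le(\Delta\log\log n)^{O(1)}y$, with an exponent independent of $C$.

\subsection{The method of Friedman and Pippenger}

This subsection adapts known tools from \cite{FP,Hax,Mon,DKN}. We need them for digraphs, and we regard $G$ as a symmetric digraph.

A digraph is \emph{$m$-joined} if it has an arc from $X$ to $Y$ for all disjoint sets $X,Y$ of size $m$. Each vertex has two \emph{slots}. The neighbors of one are its out-neighbors, and the neighbors of the other are its in-neighbors. For $D\ge20$, a \emph{$(D,m)$-host} is an $m$-joined digraph $H$ with a set $Z\subseteq V(H)$, such that every set $S$ of at most $4m$ slots has at least $D|S|$ neighbors in $Z$.

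A \emph{state} is a set of \emph{used} vertices of $Z$. Each of them is either an \emph{orphan}, or the \emph{child} of one slot of which it is a neighbor. The other vertices of $Z$ are \emph{free}. All vertices of $H$ that are not free are \emph{occupied}. Let $c(s)\le D$ be the number of children of the slot $s$. The state is \emph{good} if every set $S$ of at most $4m$ slots has at least $\sum_{s\in S}(D-c(s))$ free neighbors. The empty state is good.

\begin{lemma}\label{fp}
Releasing a used vertex, that is, making it free, preserves goodness. If a good state has at least $7Dm$ free vertices, then we can preserve goodness while adding an orphan, or a child of any slot $s$ with $c(s)<D$.
\end{lemma}

\begin{proof}
The first assertion is immediate. Call $S$ tight if equality holds in the definition of goodness. A set of between $2m$ and $4m$ slots has more than $7Dm-2m>4Dm$ free neighbors, so tight sets have fewer than $2m$ slots. By submodularity, unions of tight sets are tight.

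Let $S$ be the union of the tight sets not containing $s$. Goodness for $S\cup\{s\}$ gives a free neighbor of $s$ which is not a neighbor of $S$, and this vertex can be the child. As an orphan take a free vertex which is not a neighbor of the union of all tight sets.
\end{proof}

To \emph{add} a subgraph means to pass to a good state in which its new vertices are used. The lemmas below assume that the given vertices are occupied, that no slot starts with more than $D/2$ children, and that $7Dm$ vertices stay free throughout. We check these conditions when the lemmas are applied.

\begin{lemma}\label{prune}
Let $H$ be $m$-joined, $D\ge1$ and $|Y|\ge20Dm$. There is a set $B$ of fewer than $2m$ vertices such that every set $S$ of at most $4m$ slots of vertices outside $B$ has at least $D|S|$ neighbors in $Y\setminus B$.
\end{lemma}

\begin{proof}
Take a maximal set $R$ of at most $6m$ slots with at most $D|R|$ neighbors in $Y\setminus B$, where $B$ is the set of vertices of $R$. If $|R|\ge2m$, it has more than $|Y|-8m>D|R|$ such neighbors. So $|R|<2m$, and any violating set $S$ could be added to $R$.
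\end{proof}

\begin{lemma}\label{link}
Let $2\le b\le D/4$ and $\ell\ge3$. Let $X,Y$ be disjoint sets of size at least $m/b^{\lfloor(\ell-1)/2\rfloor}$ in a $(D,m)$-host. Then we can add a directed path of length $\ell$ from $X$ to $Y$, using at most $4m+\ell$ vertices temporarily.
\end{lemma}

\begin{proof}
Grow an out-forest from $X$ and an in-forest from $Y$, of depths $\lfloor(\ell-1)/2\rfloor$ and $\lceil(\ell-1)/2\rceil$. In each, let the $i$-th level above the last have $\lceil m/b^i\rceil$ vertices, with at most $b$ children each. An arc joins the two last levels. Keep the resulting path and release the rest.
\end{proof}

In particular, any two vertices can be joined by a path of any given length that is at least $3\log_2n$.

We use a standard consequence of the existence of a centroid. If $Q$ is a set of at least two vertices of a tree, then the tree can be \emph{split} into two subtrees with one common vertex, each containing at least a third of $Q$. The next lemma is a version of Montgomery's covering lemma \cite{Mon}.

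\begin{lemma}\label{cover}
Let $(G,Z)$ be a $(\Delta^{10},m)$-host and let $X\subset V$. Let $T$ be a tree of maximum degree at most $\Delta$, whose root is already embedded outside $X$. If $Q\subseteq V(T)$ and $|Q|\ge\Delta^{13}\sqrt{n|X|}$, then we can embed $T$, using $X$ and new vertices, so that $X$ lies in the image of $Q$.
\end{lemma}

\begin{proof}
We use induction on $|X|$. The case $X=\emptyset$ follows from Lemma \ref{fp}. Split $T$ with respect to $Q$ into $T'$ and $T''$, with the root in $T'$. It suffices to embed $T'$ so that only vertices of $Q$ are mapped to $X$, and fewer than $|X|/9$ vertices of $X$ stay uncovered.

Let $b=\Delta^8$ and $\ell=2\lceil\log_b(9n/|X|)\rceil+1$. A ball of radius $2\ell$ in $T$ has at most $\Delta^{2\ell+1}\le3\Delta^7\sqrt{n/|X|}$ vertices. Hence $T'$ has $2|X|$ disjoint descending paths of length $\ell$ that end in $Q$. Process them in order of the depth of their top vertices. For each, first extend the embedding to its top vertex. Then add the path so that it ends at an uncovered vertex of $X$, if this is possible. If it is not, embed the path in new vertices and call it a failure.

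There are at least $|X|$ failures. Suppose that $|X|/9$ vertices are uncovered at the end. By Lemma \ref{link} we can add a path of length $\ell$ from the top of some failure to an uncovered vertex. Releasing vertices preserves goodness, so this path could have been added at the time of that failure. This is a contradiction. Finish $T'$ by Lemma \ref{fp}.
\end{proof}

\subsection{Small routing networks}

A \emph{node} consists of an out-tree and an in-tree of depth at most $h$, in which each vertex at odd depth has exactly one child. The two trees are disjoint, except that their roots may coincide. The \emph{node digraph} of a family of nodes has an arc $ij$ if some arc of the host goes from depth $h$ in the out-tree of $i$ to depth $h$ in the in-tree of $j$.

\begin{lemma}\label{nodes}
Let $\kappa$ be a constant, and let $t\ge m2^{-h/3}$ be an integer. In a $(D,m)$-host we can add $\kappa t$ disjoint nodes, with $O_\kappa(ht(1+m/t)^\delta)$ vertices in total, whose node digraph is $t$-joined. The two roots of every node may be required to coincide, or to be distinct. Only $O_\kappa(m+ht)$ vertices are used temporarily.
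\end{lemma}

\begin{proof}
Let $K$ be large in terms of $\kappa$, and let $\sigma\ge1$ be the least power of two with $\sigma t\ge Km$. Then $\sigma\le2^{h/2}$. Starting from orphans, grow $\kappa t$ nodes in which each tree has $\sigma$ leaves, all at depth $h$. For this, use a path followed by a binary tree with every edge subdivided once.

Consider the at most $4^{\kappa t}$ pairs $(A,B)$, where $A$ is the set of leaves of $t$ out-trees and $B$ is the set of leaves of $t$ in-trees. We select $O_\kappa(t\sigma^\delta)$ leaves so that every pair has an arc from $A$ to $B$ with both ends selected. Keeping only the roots and the paths to the selected leaves then proves the lemma.

Call $(A,B)$ \emph{thin} if there are $A'\subseteq A$ and $B'\subseteq B$, each of size at least $t\sigma/2$, such that every vertex of $A'$ has fewer than $\sigma$ out-neighbors in $B'$. Fix such sets for every thin pair.

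\emph{Pairs that are not thin.} If $\sigma\le K$, select all leaves. Otherwise select each leaf independently with probability $K/\sigma$. Fix a pair that is not thin. While at least half of $A$ is unexposed and at least half of $B$ is unmarked, some unexposed vertex of $A$ has $\sigma$ unmarked out-neighbors in $B$. Expose it, and mark these neighbors if it is selected. At most $t$ exposures succeed. So with probability at least $1-e^{-Kt/16}$, half of $B$ gets marked. A marked vertex is then selected with probability at least $1-e^{-Kt/2}$. By a union bound, some set of $O_\kappa(t)$ leaves serves all these pairs.

\emph{Thin pairs.} Put $\beta=\sigma^{-\delta}/K$. We claim that for every nonempty family of thin pairs, some arc goes from $A'$ to $B'$ in at least a $\beta$ fraction of them. A greedy choice of $O(\kappa t/\beta)$ arcs then serves all thin pairs.

Suppose the claim is false. Take $r+1$ independent random members of the family, where $r=1/\delta$. Let $A^*$ and $B^*$ be the intersections of their sets $A'$ and of their sets $B'$, and let $e^*$ count the arcs from $A^*$ to $B^*$. Then $\mathbb Ee^*\le\beta^rt\sigma^2\le t\sigma/K$. Since the host is $m$-joined, $\min(|A^*|,|B^*|)<m+e^*$. Thus $\mathbb E|A^*||B^*|\le2(t\sigma)^2/K$. On the other hand, convexity gives
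$$\mathbb E|A^*||B^*|=\sum_{u,v}\mathbb P[u\in A',\,v\in B']^{r+1}\ge(\kappa t\sigma)^2(4\kappa^2)^{-r-1}.$$
For large $K$ this is a contradiction.
\end{proof}

We derive three kinds of networks from this lemma.

\begin{lemma}[Router]\label{router}
Let $\kappa\ge400$ be a constant, $t\ge f$ and $m\le n$. Suppose that at most $t$ vertices of a $(D,m)$-host are given, each declared a source or a sink. We can add a set of $O_\kappa(ht(1+m/t)^\delta)$ vertices, and define a $(20,t)$-host $(H',Z')$ with $|Z'|\ge(\kappa-2)t$, with the following properties.
\begin{enumerate}
\item Apart from fewer than $f$ sources and fewer than $f$ sinks, the given vertices are represented by distinct vertices of $V(H')\setminus Z'$.
\item A directed path of length $\ell$ in $H'$ from a source to a sink, with interior in $Z'$, gives a directed path of length $(2h+1)\ell+2h$ between them through the added set. Disjoint paths give disjoint paths.
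\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{nodes} to add $(\kappa+4)t$ nodes with coinciding roots. Apply Lemma \ref{prune} to the node digraph, with $D=20$ and a set $Y$ of $\kappa t$ nodes. Delete $B$ to obtain $H'$, and put $Z'=Y\setminus B$. At least $2t$ nodes remain outside $Z'$. By Lemma \ref{link}, join sources to the roots of distinct such nodes by paths of length $h$, as long as $f$ sources remain. Treat the sinks in the same way, with paths in the opposite direction. Each arc of $H'$ gives a path of length $2h+1$ between two roots.
\end{proof}

The next two lemmas concern a host of the form $(G,Z)$.

\begin{lemma}[Concentrator]\label{conc}
Let $X\subset V$ and $r\ge f$. We can add $\lesssim|X|(n/|X|)^\delta$ vertices, including a set $Q$ of at most $1000r$ \emph{outputs}, with the following property. Any set of at most $r$ vertices of $X$ can be joined to distinct outputs by disjoint paths of length at most $2h^2$, whose inner vertices are added vertices outside $Q$.
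\end{lemma}

\begin{proof}
If $|X|>1000r$, let $t=\lceil|X|/1000\rceil$. Add $1023t$ nodes with coinciding roots, and apply Lemma \ref{prune} with $D=1$ and $|Y|=20t$. Join all but fewer than $f$ vertices of $X$ to the roots of distinct nodes outside $Y\cup B$, by paths of length $h$. Let $X'$ consist of the remaining vertices of $X$ and the roots of the nodes in $Y\setminus B$. Then $|X'|\le|X|/2$. By Hall's theorem, any $r$ vertices of $X$ can be joined to $X'$ by disjoint paths of length at most $3h+1$.

Repeat this with $X'$. After at most $h/3$ rounds the current set has at most $1000r$ vertices. Give each of them a child, and let these children be the outputs.
\end{proof}

\begin{lemma}[Switchboard]\label{switch}
Let $t\ge m2^{-h/3}$, and let $X,Y$ be equal or disjoint sets of size at most $t$. We can add disjoint sets $X^*,Y^*$ of equal size $\lesssim t(n/t)^\delta$ with the following property. For all $X'\subseteq X$ and $Y'\subseteq Y$ of equal size, there is a bijection from $X^*\cup X'$ to $Y^*\cup Y'$ which maps each vertex to a neighbor, and maps $X'$ into $Y^*$.
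\end{lemma}

\begin{proof}
Add $24t$ nodes with distinct roots. Apply Lemma \ref{prune} with $D=1$ to a set of $20t$ nodes, and let $I$ be the part of this set outside $B$. Join the vertices of $X$ to distinct out-roots, and those of $Y$ to distinct in-roots, of nodes outside $I\cup B$, using paths of even length. By Lemma \ref{link}, length $O(\log(2+m/i))$ suffices when $i$ vertices remain. So these paths have total length $O(ht)$. Regard each path as a part of its tree. Release the trees of nodes outside $I$ which received no path.

Put the new vertices at even distance from the root of an out-tree into $X^*$, and those at odd distance into $Y^*$. Do the opposite in the in-trees. All vertices at odd distance have degree two in their trees. Hence each tree has a perfect matching after the deletion of any one vertex at even distance.

Let $I'$ and $I''$ be the sets of nodes joined to $X'$ and to $Y'$. The node digraph has a perfect matching from $I\cup I'$ to $I\cup I''$. Indeed, on both sides Hall's condition holds for sets of size at most $4t$, and any two larger sets span an arc. Realize this matching by edges between leaves, and match the rest of each tree involved. In every other tree, match all vertices except its vertex of $X$ or $Y$. This gives the bijection. The case $X'=Y'=\emptyset$ shows that $|X^*|=|Y^*|$.
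\end{proof}

\subsection{A universal structure}

The following construction is wasteful, and is used only for very small sets. Permutation networks were applied to tree embeddings in \cite{HMMP}.

\begin{lemma}\label{univ}
Let $\Delta\le\log n$, and let $Q$ be a set of vertices in a $(\Delta^{10},m)$-host $(G,Z)$. We can add a set $F$ of at most $|Q|e^{O((\log\log n)^2)}$ vertices with the following property. Take any family of rooted trees, each with at most $2L$ vertices, maximum degree at most $\Delta$, and at most one marked leaf, which has depth at least $y_0$. Then every injection of the roots and marked leaves into $Q$ extends to disjoint embeddings with all other vertices in $F$.
\end{lemma}

\begin{proof}
The Bene\v s network \cite{Ben} with at least $|Q|$ inputs and outputs has $O(|Q|\log n)$ vertices and maximum degree four. It realizes every bijection from inputs to outputs by vertex-disjoint paths of length $O(\log n)$. Add a subdivision of it in which edges become paths of length $\ell=\lceil3\log_2n\rceil$.

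Join each $q\in Q$ to its own input by a path of length $\ell$. Also grow a path of length $L$ from $q$, and another from its own output. For every $i$, join the $i$-th vertices of these two paths by a path of length $\ell$ and by a path of length $\ell+1$. Now any disjoint pairs of vertices of $Q$ can be joined by disjoint paths of any prescribed lengths between $y_0$ and $2L$.

Let $U_0$ be a single vertex. Let $U_{i+1}$ be a path with $2L$ vertices, rooted at one end, with $\Delta$ copies of $U_i$ hanging from each vertex. Following largest subtrees shows that $U_i$ contains, root to root, every rooted tree of maximum degree at most $\Delta$ with at most $\min(2^i,2L)$ vertices. Grow a copy of $U_{\lceil\log_2(2L)\rceil}$ from each vertex of $Q$ and each vertex added so far. Each copy has $e^{O((\log\log n)^2)}$ vertices. To embed the family, first embed the paths from the roots to the marked leaves, and then use these copies.
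\end{proof}

\subsection{Cutting the tree into pieces}

Let $d^{1/9}\le k\le\log^5n$ and $\Lambda=\lfloor k^{1/10}\rfloor$. We decompose a rooted tree into vertex-disjoint subtrees, called \emph{clusters}, joined by vertex-disjoint bare paths, called \emph{gaps}. The ends of the gaps lie in clusters and are called \emph{ports}. Some clusters are \emph{fixed}. The components left after deleting the fixed clusters are \emph{pieces}. The ports of fixed clusters adjacent to a piece are its \emph{pins}.

\begin{lemma}\label{cut}
Let $T$ be a rooted tree with at most $n$ vertices and $O(n/k)$ leaves, in which the root and at most three other vertices are distinguished. There is a decomposition as above, with the distinguished vertices in fixed clusters, such that the following hold.
\begin{enumerate}
\item There are $O(n/k)$ gaps, each of length at least $\Lambda^2/2$. The clusters have $\lesssim nk^{-4/5}$ vertices in total.
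\item Each piece has at most $L$ vertices, one \emph{upper} pin above it, and at most one \emph{lower} pin below it.
\item Each piece is partitioned into \emph{branches}. A branch is a descending alternating sequence of gaps and clusters. It starts with a gap, at the upper pin or at a port of another branch, and it ends with a cluster or at the lower pin.
\item The clusters of a branch have \emph{ranks} in $\{1,\dots,y_0\}$. Give rank $y_0$ to the start of the branch, and to its lower pin if it has one. Between any two of these objects, of ranks $y\le y'$, the gaps have total length at least $\Lambda^2y/2$.
\item For $y<y_0$, the clusters of rank $y$ have at most $L^{2y+2}$ isomorphism types. Here isomorphisms preserve the set of ports, and the ports through which the cluster's own branch enters and leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeatedly cut at a lowest vertex with more than $L$ remaining descendants. Add the distinguished vertices to the cut vertices, and close this set under lowest common ancestors. This gives a set $S$ of $O(n/L+1)$ vertices. Each component of $T-S$ has $O(L)$ vertices, and by cutting at the threshold $L-1$ we may take this bound to be $L$. It has one neighbor in $S$ above it and at most one below it.

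Partition the edges meeting each component into descending paths. If the component has two neighbors in $S$, the first path joins them. Every other path always continues into the largest subtree, until it reaches a leaf. A descending route within a component meets $O(\log L)$ of these paths.

Initially, every vertex which lies in $S$ or has degree other than two is a cluster, with \emph{weight} equal to its degree. The total weight is $O(n/k)$. Weights are added when clusters merge. Process each path $\Pi$ after all paths that hang from it. A cluster meeting $\Pi$ is an \emph{end cluster} if it contains the top of $\Pi$ or a vertex of $S$. End clusters have rank $y_0$. The rank of any other cluster is the minimum of $y_0$ and its weight. While two clusters of ranks $y\le y'$ are separated by fewer than $\Lambda^2y$ edges of $\Pi$ that lie in no cluster, merge them with the part of $\Pi$ and the clusters between them.

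We count the edges absorbed in this way. If neither cluster is an end cluster, charge them to the lighter one, whose weight at least doubles. If exactly one is an end cluster, charge them to the other one. Each unit of weight is charged at most $\Lambda^2$ at a time, and $O(\log L)$ times in total. Two end clusters merge at most once in each component with two neighbors in $S$, and there are at most $|S|$ such components. So the number of absorbed edges is
$$O\big(\Lambda^2(n/k)\log L+\Lambda^2y_0n/L\big)\lesssim nk^{-4/5}.$$

Finally, extend every cluster by one edge in each direction, so that the ports are distinct. Declare the clusters meeting $S$ fixed. The branches are the parts of the paths $\Pi$ below their top clusters, and Properties 1--4 follow. A cluster of weight $y$ is a subdivision of a tree with at most $y$ edges. Choosing this tree, the lengths and the labels of the ports gives at most $(16L)^{y+1}$ possibilities.
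\end{proof}

\subsection{Spelling a word in a layered graph}

Let $M$ be a large integer and let $\rho=10^4\log_2M$. Consider an alphabet whose letters have weights in $\{1,\dots,M\}$, with at most $M^y$ letters of weight $y$. Letters of weight one are \emph{light}, and the others are \emph{heavy}. A word of length $r$ with weights $y_1,\dots,y_r$ is \emph{spaced} if every heavy position $j$ satisfies $\rho y_j\le j\le r-\rho y_j$, and any two heavy positions $i\ne j$ satisfy $|i-j|\ge\rho\min(y_i,y_j)$.

\begin{lemma}\label{word}
Let $w^1,\dots,w^N$ be spaced words of the same length $r\le M$. Let $V_i=\{i\}\times[N]$ for $0\le i\le r$, and for $i\ge1$ label $(i,p)$ by the $i$-th letter of $w^p$. Suppose that consecutive layers are joined by bipartite graphs which have an edge between any two sets of size $\phi$. If $N\ge M^{62}\phi$, then for some $p$ there is a path from $(0,p)$ through $V_1,\dots,V_r$ whose labels spell $w^p$.
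\end{lemma}

The difficulty is that a heavy letter may label far fewer than $\phi$ vertices.

\begin{proof}
\emph{Steps.} The \emph{shadow} of a heavy position $j$ is the interval $[j-10y_j,j+10y_j]$. Fix $j$ and $t$. Consider the heavy positions $i\ne j$ with $y_i\le y_j$ whose shadows meet $[j-t,j+t]$. They satisfy $|i-j|\le2t$. By spacing, those with $2^e\le y_i<2^{e+1}$ have total weight at most $8t/\rho$. So all of them together have weight at most $t/1000$, and their shadows cover at most $21t/1000$ positions. None of these shadows contains $j$.

A \emph{step} of a word is a segment $[a,b]\subseteq[0,r]$, traversed in either direction and ending at a light position, of one of two kinds. It is \emph{short} if $b=a+1$. It is \emph{long} if its interior is nonempty and equals the union of the shadows of the heavy positions in that interior. Cutting $[0,r]$ at all positions outside the shadows divides it into steps.

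Let $j$ be a heaviest interior position of a long step $[a,b]$, and put $y=y_j$. The estimate above, with $t=11y$, shows that $j-a$ and $b-j$ lie between $10y$ and $11y$, and that the letters read along the step have total weight at most $24y$. Cut $[a,j]$ and $[j,b]$ at the positions outside the shadows of the other interior heavy positions. The same estimate shows that each is divided into shorter segments, at least $9y$ of which have length one. Each of these segments is a step when traversed towards a light position.

We identify two steps, possibly of different words, if they have the same segment and direction, and read the same letters after their initial position. For a step $u$ and a set $X$ in its initial layer, let $R_u(X)$ be the set of ends of the paths from $X$ which read these letters. Let $C_u$ be the set of all vertices of its final layer which are labeled by its final letter.

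Put $\Gamma=M^{50}$. Let $\phi_u=\phi$ for a short step, and $\phi_u=\phi\Gamma^{-y}$ for a long step as above. There are at most $M^3$ short steps. There are at most $(2M)^W$ sequences of letters of total weight at most $W$, and hence at most $M^{49y}$ long steps with a given $y$. Therefore $\sum_u\phi_u\le2M^3\phi$.

\emph{Removing bad vertices.} Consider families $(B_u)$, where $B_u$ is a subset of the initial layer of $u$. Write $B$ for their union, and $B_{<u}$ for the union over all steps strictly shorter than $u$. Choose a family which maximizes $\sum_u|B_u|$ subject to
\begin{equation}\label{bad}
|B_u\setminus B_{<u}|\le\phi_u\quad\text{and}\quad|R_u(B_u)\setminus B|\le\Gamma|B_u|\qquad\text{for all }u.
\end{equation}
Then $|B|\le2M^3\phi$.

Call a letter of weight $y$ \emph{scarce} in $V_i$ if it labels fewer than $M^{60}\phi/(2M)^y$ vertices of $V_i\setminus B$. Scarce letters label at most $M^{60}\phi$ vertices of $V_i\setminus B$. As $N>|B|+M^{61}\phi$, there is an index $p$ such that no vertex $(i,p)$ lies in $B$ or has a scarce label. We prove the following for every step $u$ of $w^p$, by induction on its length.
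\begin{enumerate}
\item[(i)] If $X\cap B_{<u}=\emptyset$ and $|X|\ge\phi_u$, then $|C_u\setminus R_u(X)|<\phi$.
\item[(ii)] If $X\cap(B_{<u}\cup B_u)=\emptyset$, then $|R_u(X)\setminus B|\ge\min(\Gamma|X|,\phi)$.
\end{enumerate}
The lemma follows by applying (ii) along $[0,r]$, starting from $X=\{(0,p)\}$.

\emph{(i) implies (ii).} Suppose that $X$ violates (ii). Adding $X$ to $B_u$ preserves all conditions in (\ref{bad}), except possibly the first one for $u$. By maximality, $X'=(B_u\cup X)\setminus B_{<u}$ has more than $\phi_u$ vertices. So (i) gives $|R_u(X')\setminus B|>M^{59}\phi/2-\phi$. But this set has at most $\Gamma|B|+\phi\le3M^{53}\phi$ vertices, a contradiction.

\emph{Proof of (i).} For a short step this is the hypothesis of the lemma. Let $u$ be long, with $j$ and $y$ as above, and say that it runs from $a$ to $b$. Among the segments of $[a,j]$ choose one of length one, say $[c,c+1]$, with at least $4y$ segments on each side. By (ii) for shorter steps, $X$ reaches at least $\phi$ vertices of $V_c$.

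Let $Y$ be the set of correctly labeled vertices of $V_j\setminus B$ which $X$ does not reach. If $|Y|\ge\phi\Gamma^{-y}$, then (ii), applied backwards, shows that $Y$ reaches at least $\phi$ vertices of $V_{c+1}$. An edge between the two reached sets completes a correctly labeled path from $X$ to $Y$, which is impossible. Thus $|Y|<\phi\Gamma^{-y}$. The letter at $j$ is not scarce, so $X$ reaches at least $\phi\Gamma^{-y}$ vertices of $V_j\setminus B$.

By (ii) again, these vertices reach at least $\phi$ vertices outside $B$ at the start of the last segment of $[j,b]$. Applying (i) to that segment completes the induction.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to absorbing a reservoir}

Let $T$ be a tree with $n$ vertices, maximum degree at most $\Delta$, and $n/k_0$ leaves. Put
$$k=\min(k_0,\log^5n),\quad m=\lceil n/(2d)\rceil,\quad D=\Delta^{10},\quad a_j=2^{-j}nd^{-1/3}.$$
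The pair $(G,V)$ is a $(2D,m)$-host. Add a set $Y$ of $a_0/2$ orphans, apply Lemma \ref{prune} to it, and give $D$ children to every slot of the resulting set $B$. Let $A_0$ be the set of used vertices, and let $Z=V\setminus A_0$. Then $a_0/2\le|A_0|\le a_0$, and both $(G,A_0)$ and $(G,Z)$ are $(D,m)$-hosts. We start each of them in the empty state.

Split $T$ with respect to $V(T)$, and let $T^*$ be the part with more leaves of $T$. Split $T^*$ in the same way, and let $T_3$ be the part with more leaves of $T$. Split the other part of $T^*$ into $T_1$ and $T_2$. We distinguish the three vertices at which we split, and root $T_1$ and $T_2$ at their common vertex. Now $|T^*|\le2n/3+1$, each $T_i$ has at least $n/27$ vertices, and $T_3$ contains at least a quarter of the leaves of $T$.

\begin{propos}\label{abs}
Let $0\le b_0\le|A_0|$. There are a good state of $(G,Z)$, with set $U$ of used vertices, and images of the distinguished vertices, with the following property. For every $A'\subseteq A_0$ of size $b_0$, these images extend to an embedding of $T^*$ onto $U\cup A'$.
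\end{propos}

Let us deduce the theorem. Divide the rest of $T$ into edge-disjoint subtrees $T_4$ and $T_5$, where $T_4$ meets $T^*$ and $a_0/10\le e(T_5)\le a_0/5$. Apply the proposition with $b_0=|A_0|-e(T_5)+20Dm$. Note that $|U|=|T^*|-b_0$. So we can embed $T_4$ in $Z$ by Lemma \ref{fp}, leaving exactly $20Dm$ free vertices. Since $a_0/10\ge\Delta^{13}\sqrt{20Dmn}$, Lemma \ref{cover} in the host $(G,A_0)$ embeds $T_5$ so that it covers these vertices. Exactly $b_0$ vertices of $A_0$ remain, and the proposition completes the embedding of $T$.

It remains to prove Proposition \ref{abs}. All additions below are made in $(G,Z)$, unless stated otherwise. Apart from the image of $T^*$, they occupy $nd^{-\Omega(1)}$ vertices at any time, so at least $n/4$ vertices stay free. Each vertex takes part in a bounded number of constructions and gets at most $10\Delta+300\le D/2$ children. The standing assumptions of Section 4.1 therefore hold.

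\subsection{Building the levels}

Let $J\ge0$ be least with $a_J\le n/k^3$. Embed $T_1$. If $J=0$, also embed $T_2$, put $F=\emptyset$, and go to Section 5.4. Otherwise $k\ge d^{1/9}$, and hence $\Delta\le\log n$. Also $J=O(\log\log n)$. Put
$$M=L^2,\quad N=3M^{62}f,\quad\theta=NL^4,\quad g_1=(2h+1)h+2h,\quad g=(2h+1)g_1+2h.$$
Note that $g\lesssim1$, and that $\theta e^{O((\log\log n)^2)}\le n2^{-h/4}$. The last quantity is smaller than $n$ divided by any fixed power of $\log n$.

Decompose $T_1$ and $T_2$ by Lemma \ref{cut}. Call a piece with $x$ vertices \emph{plain} if the number of its cluster vertices, plus $\Lambda$ times the number of its gaps, is at most $xk^{-1/2}$. By Property 1 of that lemma, the plain pieces of $T_1$ have at least $n/30$ vertices in total.

Let $0\le j<J$. Suppose we have an occupied set $A_j$ and an integer $b_j$ with $0\le b_j\le|A_j|\le a_j$. Write $a=a_j$ and $s=n/a$, so that $d^{1/3}\le s<k^3$. Put $q=\lceil s^{0.02}\rceil$ and $t=\lceil as^{-0.01}\rceil$. Level $j$ has three parts.

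\medskip\noindent\emph{Threads.}
Divide $A_j$ into $q$ sets of size at most $\lceil a/q\rceil$. For the $i$-th set add a switchboard $(X_i^*,Y_i^*)$, with this set as both $X$ and $Y$. By adding disjoint edges, with one end on each side, we may give all sets $X_i^*$ and $Y_i^*$ the same size $\lesssim as^{2\delta}/q$. For each $i<q$, join all but fewer than $f$ vertices of $Y_i^*$ to distinct vertices of $X_{i+1}^*$, by paths of length $h$. Let $W$ be the set of all vertices just added. Then $|W|\lesssim as^{2\delta}$.

The vertices of the sets $X_i^*$ which received no path are \emph{starts}. Those of the sets $Y_i^*$ are \emph{ends}. For any $A'\subseteq A_j$, the bijections of Lemma \ref{switch} and the added paths partition $W\cup A'$ into paths from starts to ends. We call these paths \emph{threads}. There are $\lesssim as^{-0.018}$ threads, and each has length at most $q(h+2)\le\Lambda$.

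\medskip\noindent\emph{Stock.}
Assign to this level some plain pieces of $T_1$, not assigned before, with $p$ vertices in total, where
$$|W|+b_j+t\le p\le|W|+b_j+t+L.$$
There are enough pieces, since the sum of $p$ over all levels is $nd^{-\Omega(1)}$. Release the images of the inner vertices of their gaps, and keep the images of their clusters. For each length from $1$ to $2g$, add $2t$ new paths of that length, called \emph{fillers}. The kept clusters and the fillers form the \emph{stock}.

\medskip\noindent\emph{Networks.}
Orient the fillers. As sources take the upper ends of the gaps of the assigned pieces, and the last vertices of the fillers and threads. As sinks take the lower ends of these gaps, and the first vertices of the fillers and threads. These sets do not depend on $A'$. Add a router $(H',Z')$ for them, with parameter $t'=10gt$ and a sufficiently large absolute constant $\kappa$.

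Also add two concentrators with $r=2NL^2$. The first is for the ends of the threads and the pins of the assigned pieces, and has outputs $Q_j$. The second is for the starts of the threads, and has outputs $Q_j^*$.

\medskip
Let $A_{j+1}$ consist of the vertices of the stock, the router and the concentrators, except for $Q_j^*$. Then $|A_{j+1}|\lesssim ts^{2\delta}$, so $|A_{j+1}|\le a_{j+1}$. Put
$$b_{j+1}=|A_{j+1}|-(p-|W|-b_j).$$
This lies between $0$ and $|A_{j+1}|$, because there are more than $t+L$ fillers.

When all levels are built, embed $T_2$ so that every vertex of $\bigcup_jQ_j^*$ is the image of an upper pin. Lemma \ref{cover} allows this, since $T_2$ has at least $n/(30L)$ pieces. Call the pieces below these pins \emph{reserved}, and release their images. Apply Lemma \ref{univ} to the set consisting of $\bigcup_jQ_j$ and the pins of the reserved pieces. This adds a set $F$ with $|F|\le n2^{-h/4}\le a_J$.

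\subsection{Using the levels}

Fix a level $j$ and a set $A'\subseteq A_j$ with $\big||A'|-b_j\big|\le j\theta$. Consider the threads that partition $W\cup A'$.

\begin{claim}\label{run}
All but fewer than $NL$ of the pieces of level $j$ can be embedded disjointly, attached to their pins, in the threads, the stock and the router of this level. Every thread is used either entirely or not at all, and at most $NL^2$ threads are unused.
\end{claim}

\begin{proof}
We first plan where the threads will go. Divide each gap into \emph{links} of length $g$, alternating with subpaths intended for threads or fillers, so that it begins and ends with a link. Place the threads greedily, always leaving at least $2g+1$ edges of the gap. The rest of each gap can be completed with links and fillers.

If some thread were not placed, each gap would have at most $2\Lambda$ edges left. The pieces are plain, so this would give
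$$p(1-3k^{-1/2})\le|W|+|A'|+g\cdot(\text{number of threads}).$$
This contradicts $p\ge|W|+b_j+t$, since each of $3pk^{-1/2}$, $j\theta$ and the last term is less than $t/3$. So all threads are placed, and at most $2t$ vertices of the pieces lie outside their places. In particular there are enough fillers.

Each branch now defines a word. Its light letters are its thread places and filler places, with the kind and the length as the letter. A cluster of rank $y<y_0$ gives a letter of weight $y+1$, namely its isomorphism type. Each cluster of rank $y_0$, and each lower pin, is a letter of its own, of weight $y_0+1$. There are at most $M^y$ letters of weight $y$.

A light letter and a link together take at most $2\Lambda$ edges. By Property 4 of Lemma \ref{cut}, objects of ranks $y\le y'$ are therefore at least $\Lambda y/4\ge\rho(y+1)$ positions apart. So each word becomes spaced, and has length at most $M$, after we append $\rho(y_0+1)$ copies of a dummy light letter.

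We embed the branches one at a time, each after the branch from which it starts. For a letter we may use any unused thread, filler or kept cluster of the right type. The unused copies then always suffice for the remaining letters. Links are realized by paths of length $g_1$ in $H'$, where we maintain a good state. They use at most $2t\le t'$ vertices of $Z'$ in total.

Suppose that at least $NL$ pieces are unfinished. Choose $N$ of them whose next branches have the same number $r\le L$ of letters. Assign distinct unused copies to all letters of these $N$ branches. Let $V_0$ be the set of images of their starting ports, and let $V_i$ be the set of copies assigned to their $i$-th letters.

For each $1\le i\le r$, apply Lemma \ref{router} \emph{inside the host $(H',Z')$}, with parameter $2N$ and constant $400$. The sources are the exits of the members of $V_{i-1}$, and the sinks are the entries of the members of $V_i$, as far as they are represented in $H'$. These $r$ disjoint inner routers have $\lesssim LN(n/N)^\delta$ vertices, which is less than $t'$. Their construction uses $O(t')$ vertices temporarily, and gives each slot at most four children. So there is room for it if $\kappa$ is large.

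Join $x\in V_{i-1}$ to $x'\in V_i$ if the host of the $i$-th inner router has a path of length $h$, as in Lemma \ref{router}, from the exit of $x$ to the entry of $x'$. Among any $3f$ members of either layer, at least $f$ are represented in this inner router. By Lemma \ref{link} there is thus an edge between any two sets of size $3f$. For the dummy letters append layers joined by complete bipartite graphs.

Lemma \ref{word} gives a path which spells one of the $N$ words from its own starting port. Its edges come from different inner routers. So they give disjoint paths of length $g_1$ in $H'$, and hence disjoint links of length $g$ in $G$. This embeds one more branch. Keep these paths, and release all other vertices of the inner routers.

Continue until fewer than $NL$ pieces are unfinished, and then undo the embeddings of the unfinished pieces. The number of unused threads equals the number of thread places in these pieces, which is at most $NL^2$.
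\end{proof}

We now deal with the exceptions. Use the second concentrator to join the starts of the unused threads to distinct vertices of $Q_j^*$. These vertices are upper pins of reserved pieces. Use the first concentrator to join the ends of the unused threads, and the pins of the unfinished pieces, to distinct vertices of $Q_j$.

Each resulting path, from a pin to $Q_j$, has length at most $\Lambda+4h^2$. This is much less than the length of a gap. We take the path as the image of the part of the gap next to that pin. What remains of each piece concerned is a tree as in Lemma \ref{univ}. If the piece has a lower pin, the depth condition follows from Property 4 of Lemma \ref{cut}. We postpone these trees.

All of $W\cup A'$ is now covered. The number of covered vertices of $A_{j+1}$ differs from $p-|W|-|A'|$ by at most $\theta$. So the number of its uncovered vertices differs from $b_{j+1}$ by at most $(j+1)\theta$, and we can pass to the next level.

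Start from any $A'\subseteq A_0$ of size $b_0$, and run all levels in order. Then embed the postponed trees and the untouched reserved pieces by Lemma \ref{univ}. We obtain an embedding of $T_1\cup T_2$. Its image consists of $A'$ and all used vertices of $Z$, except for a subset of $A_J\cup F$. By counting vertices, the size $b$ of this subset does not depend on $A'$.

\subsection{The last absorber}

Put $A=A_J\cup F$, so that $|A|\le2a_J$. If $J=0$, put $b=b_0$. To finish the proof it suffices to add a set $W^*$ with the following property. For every $A'\subseteq A$ of size $b$, the tree $T_3$ can be embedded from its root so that its other vertices cover exactly $W^*\cup A'$, with fixed images of the distinguished vertices.

\medskip\noindent\emph{Case 1: $k=k_0$.}
Let $s=n/a_J$, so that $s\ge\max(k^3,d^{1/3})$. Add a set $X$ of $b$ orphans, and a switchboard $(X^*,Y^*)$ for $X$ and $Y=A$, with $t=2a_J$. This is allowed, because either $a_J=a_0\ge m$ or $a_J\ge n/(2k^3)\ge f$. We have $|X\cup X^*|\le ns^{-0.9}$. The number of vertices of $T_3$ which are adjacent in $T_3$ to leaves of $T$ is at least
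$$\frac n{4\Delta k}\ge\Delta^{13}ns^{-0.45}.$$
By Lemma \ref{cover} we can embed $T_3$ so that such vertices cover $X\cup X^*$. For each vertex of $X\cup X^*$, release the image of one adjacent leaf. For any $A'$, the switchboard places these leaves bijectively on $Y^*\cup A'$.

\medskip\noindent\emph{Case 2: $k=\log^5n<k_0$.}
Now $|A|\le2n/\log^{15}n$, and the usual absorbing method \cite{RRS,Mon} applies. For a vertex $v$, add a cycle $vx_0z_0x_1z_1\dots x_{r-1}z_{r-1}v$, where $r=\Theta(\log n)$ is odd. For every $i\ne0$ join $z_i$ to $x_{i+2}$ by a path of length $O(\log n)$, with indices modulo $r$. Together with the edges $x_iz_i$, these paths form one path from $x_2$ to $z_0$. Together with the other edges of the cycle, they form a path with the same ends, on the same vertices and $v$. Call this graph a \emph{gadget} for $v$.

Montgomery \cite{Mon} proved the following for all large $q$. There is a bipartite graph of maximum degree at most $100$, with classes $X$ and $Y\cup Y'$, where $|X|=3q$ and $|Y|=|Y'|=2q$, such that $X$ can be matched onto the union of $Y$ and any $q$ vertices of $Y'$.

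Take $q=\lceil2n/\log^{15}n\rceil$. Identify $A$ with a subset of $Y'$. Identify $Y$ and $q-b$ further vertices of $Y'$ with new orphans, and delete the rest of $Y'$. For every edge $xv$ with $x\in X$, add a gadget for $v$.

The tree $T_3$ has $O(n/\log^5n)$ leaves. So it has $3q$ disjoint bare paths of length $y_0$ that avoid the distinguished vertices. Index them by $X$. Embed $T_3$ and release the interiors of these paths. For each $x\in X$, use Lemma \ref{link} to chain the gadgets of $x$ between the ends of its bare path. Choose the length of the last connection so that the total length is $y_0$ when exactly one gadget passes through its vertex $v$. For any $A'$, the matching tells each bare path which vertex to absorb.

\medskip
This proves Proposition \ref{abs}, and with it Theorem \ref{main}. \hfill$\Box$

\section{Concluding remarks}

\begin{itemize}
\item The main remaining question is whether Theorem \ref{main} holds with $d$ depending on $\Delta$ alone. In our proof the factor $\log\log n$ has two sources. One is the length $h$, which makes failures rare enough for Lemma \ref{univ}. The other is that clusters can occur at about $\log\log n$ different scales, and Lemmas \ref{cut} and \ref{word} pay for each scale. The second seems harder to avoid.

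\item The dependence on $\Delta$ cannot be linear throughout the range. A random $2$-lift of $K_{n/2}$ is almost surely an $(n,cn/\log n)$-expander for a small constant $c$. In it, every vertex is at distance at least three from its twin. So it contains no spanning tree of radius two, although there is such a tree of maximum degree $\lceil\sqrt n\rceil$. Thus the exponent of $\Delta$ in Theorem \ref{main} must be at least two. It would be interesting to find its best value.
\end{itemize}

\end{document}
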